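# Irreducible uniform lattices: non-positive curvature and automaticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no irreducible uniform lattice in the product of a semisimple real Lie group and the automorphism group of a locally finite tree is automatic. The same holds for irreducible uniform lattices in real Lie groups of higher rank, and for cocompact $S$-arithmetic groups of higher rank with a non-compact archimedean factor. This proves a strong form of a conjecture of Hughes and Valiunas. It also gives $\mathrm{CAT}(0)$ groups and hierarchically hyperbolic groups which are not automatic. The proof uses the ergodic theory of maximal flats.

## 1. Introduction

Let $H$ be a non-trivial connected semisimple real Lie group with trivial centre and no compact factors. Let $\mathcal T$ be a locally finite leafless tree, other than a line, on which $T=\mathrm{Aut}(\mathcal T)$ acts cocompactly. These conventions hold throughout. A *uniform lattice* is a discrete cocompact subgroup. We call it *irreducible* if none of its finite index subgroups is a direct product of two infinite groups.

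The standard reference for automatic and biautomatic groups is [ECH+92]. Many non-positively curved groups are biautomatic, including hyperbolic groups, cocompactly cubulated groups [NR98] and uniform lattices on Euclidean buildings [Świ06]. Whether every $\mathrm{CAT}(0)$ group is automatic is a long-standing question; see [FHT11] and [Ree22, §6]. Leary and Minasyan [LM21] found the first $\mathrm{CAT}(0)$ groups which are not *bi*automatic. Their obstruction comes from a commensurated abelian subgroup, and was developed further in [Hug21, SV25].

The closest earlier work is that of Hughes and Valiunas [HV22]. They constructed one irreducible uniform lattice in $\mathrm{PSL}_2(\mathbb R)\times T$ which is a hierarchically hyperbolic group (HHG) but is not biautomatic. Their proof needs the failure of residual finiteness to produce large centralisers, and biautomaticity to make those centralisers quasiconvex. They asked whether their lattice is automatic [HV22, Question 1.1]. They also conjectured that an irreducible uniform lattice in $H\times T$ which is not residually finite is never biautomatic [HV22, Conjecture 1.3]. We prove the conjecture with a stronger conclusion and without the hypothesis on residual finiteness.

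**Theorem A.** *No irreducible uniform lattice in $H\times T$ is automatic.*

The method also works when there is no tree.

**Theorem B.** *If $H$ has real rank at least $2$, then no irreducible uniform lattice in $H$ is automatic.*

The biautomaticity of $S$-arithmetic lattices is raised as an open problem in [HV22, §1]. We settle the cocompact case whenever there is a non-compact archimedean factor.

**Theorem C.** *Let $\mathbf G$ be an absolutely almost simple anisotropic group over a number field $\mathbb K$, and let $S$ be a finite set of places containing the archimedean ones. Suppose that $\sum_{v\in S}\operatorname{rank}_{\mathbb K_v}\mathbf G\ge2$ and that $\mathbf G(\mathbb K_v)$ is non-compact for some archimedean $v$. Then no $S$-arithmetic subgroup of $\mathbf G(\mathbb K)$ is automatic.*

Neither hypothesis can be dropped, as hyperbolic groups and lattices on buildings show.

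To our knowledge, no $\mathrm{CAT}(0)$ group and no HHG was previously known not to be automatic. In particular, the next result shows that the first of the two statements in [HV22, Corollary B] is false.

**Corollary D.** *There are torsion-free HHGs which act geometrically on the product of the hyperbolic plane and a tree and are not automatic. They can be chosen residually finite, or not residually finite.*

*Proof.* Apply Theorem A to the lattice of [HV22, Theorem A], and to a torsion-free irreducible uniform $S$-arithmetic lattice in $\mathrm{PSL}_2(\mathbb R)\times\mathrm{PSL}_2(\mathbb Q_p)$. Both are HHGs by [HV22, Proposition 6.4]. ∎

**Corollary E.** *There is a closed non-positively curved Riemannian $4$-manifold whose fundamental group is not automatic. Automaticity is not a quasi-isometry invariant.*

*Proof.* Apply Theorem B to a torsion-free irreducible uniform lattice in $\mathrm{PSL}_2(\mathbb R)^2$. It is quasi-isometric to a product of two surface groups, which is biautomatic. ∎

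For biautomaticity we obtain a classification with no irreducibility assumption.

**Corollary F.** *A uniform lattice in $H$ or in $H\times T$ is biautomatic if and only if it has finite index in a direct product of hyperbolic groups.*

We do not know whether "biautomatic" can be replaced by "automatic" in Corollary F, since we cannot pass an automatic structure to a direct factor. We also do not treat Euclidean factors, so our results say nothing about the Leary–Minasyan groups.

**Question 1.1.** Can the direct product of a lattice from Theorem A or B with a hyperbolic group be automatic?

### 1.1. Outline of the paper

Section 2 contains the background. We then suppose that one of our lattices is automatic, and lift its automaton to a directed graph lying over the Cayley graph.

In Section 3 we attach to almost every maximal flat a family of disjoint bi-infinite paths in this graph, called lines. In Section 4 we show that the lines fall into finitely many classes under synchronous fellow travelling. We also show that each simple root of $H$ either escapes to infinity along lines or is tight along them.

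Section 5 rules out an escaping root. Lines can be transported along the two corresponding root subgroups, and a small closed loop fixes most lines because the automaton is finite. Ergodicity upgrades this to an action of the universal cover of $\mathrm{SL}_2(\mathbb R)$. For this action the diagonal subgroup has positive drift, which is incompatible with the Weyl reflection. Section 6 rules out the case where all simple roots of $H$ are tight. Section 7 deduces the main results.

Playing the discreteness of an automaton against a dense projection is the idea of [HV22]. Our space of limiting configurations is in the spirit of [NS92, CP93], and the measure on it is a form of Furstenberg's boundary map. The counting in Section 3 is of the kind used in [BK89]. Transport around loops is modelled on the periodic cycle functionals of [KK96, DK05], and the use of ergodicity along a Weyl wall comes from [KS96].

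## 2. Preliminaries

### 2.1. Lattices

**Lemma 2.1.** *Let $\Gamma<H\times T$ be a uniform lattice. There is a splitting $H=H_1\times H_2$, with possibly trivial factors, such that:*

1. *$\Gamma_1=\Gamma\cap(H_1\times T)$ is a uniform lattice in $H_1\times T$ with dense projection to $H_1$;*
2. *$\Gamma_2=\Gamma\cap H_2$ is a uniform lattice in $H_2$, and $\Gamma_1\times\Gamma_2$ has finite index in $\Gamma$.*

*In particular, an irreducible uniform lattice projects densely to $H$.*

*Proof.* A vertex stabiliser projects to a lattice in $H$. By Borel density, the closure of the projection of $\Gamma$ therefore has normal identity component $H_1$. Let $H_2$ be the complementary factor. The closure is $H_1\times\Lambda$ with $\Lambda<H_2$ discrete. Since $H_1\times T$ is open in $H_1\times\Lambda\times T$, we obtain (1).

The centraliser of $\Gamma_1$ in $H_1\times T$ is trivial. In the first factor this follows from density. In the second, it holds because an automorphism of $\mathcal T$ with bounded displacement is trivial. As $\Gamma_1$ is finitely generated, its normaliser in $H_1\times T$ is discrete, and so contains $\Gamma_1$ with finite index. The projection of $\Gamma$ to $H_1\times T$ lies in this normaliser, and the preimage of $\Gamma_1$ is $\Gamma_1\times\Gamma_2$. This gives (2). ∎

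We treat three settings together. Each comes with a complex $\Delta$.

**(I)** $H$ has real rank at least $2$, $\Gamma<H$ is an irreducible uniform lattice, and $\Delta$ is a point.

**(II)** $\Gamma<H\times T$ is a uniform lattice with dense projection to $H$, and $\Delta=\mathcal T$.

**(III)** $\mathbf G$ is as in Theorem C and is simply connected, and $\Gamma=\mathbf G(\mathcal O_S)$. Here $H$ is the quotient of $\prod_{v\mid\infty}\mathbf G(\mathbb K_v)$ by its centre and compact factors. We let $D$ be the product of the non-compact groups $\mathbf G(\mathbb K_v)$ with $v\in S$ finite, and assume $D\ne1$. The complex $\Delta$ is the Bruhat–Tits building of $D$.

Let $X_H=H/K$ be the symmetric space of $H$. In each setting $\Gamma$ acts geometrically on the $\mathrm{CAT}(0)$ space $X=X_H\times\Delta$. Fix a basepoint $o=(o_H,o_\Delta)$ with $o_H=K$.

The following is the automorphic bound of Gorodnik, Maucourant and Oh, which rests on work of Clozel, read through strong approximation.

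**Theorem 2.2** ([GMO08, §1.5 and §3]). *In setting (III), the action of $H\times D$ on $\Gamma\backslash(H\times D)$ is mixing. For each compact open subgroup $K_D<D$ there are $C,c>0$ such that*
$$|\langle \xi f,f'\rangle|\le Ce^{-c\,d(o,\xi o)}\|f\|_2\|f'\|_2$$
*for all $\xi\in D$ and all $(K\times K_D)$-invariant $L^2$-functions $f,f'$ of mean zero.*

### 2.2. Frames and flats

Let $A=\exp\mathfrak a$ be a maximal split subgroup of $H$ such that $Ao_H$ is a maximal flat. Put $k=\dim\Delta$ and $r=\dim\mathfrak a+k$. We identify $\mathbf A=A\times\mathbb Z^k$ with the subgroup $\mathfrak a\times\mathbb Z^k$ of $\mathbb R^r$.

The space of *frames* is $\mathcal X=H\times\mathcal F$, where $\mathcal F$ is as follows.

- In (I), $\mathcal F$ is a point.
- In (II), $\mathcal F$ is the space of geodesics $\eta\colon\mathbb R\to\mathcal T$ with $\eta(0)$ a vertex, and $\mathbb Z$ acts by shifting. The set of geodesics with $n\geq2$ prescribed consecutive values $v_1,\dots,v_n$ at given integer times has measure $\prod_{1<i<n}(\deg v_i-1)^{-1}$.
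- In (III), $\mathcal F=D$ with Haar measure. Here $\mathbb Z^k$ is the lattice in a maximal split torus obtained by evaluating cocharacters at uniformisers. It acts cocompactly by translations on a standard apartment through $o_\Delta$. We identify $\eta\in D$ with its restriction to this apartment.

Put $G=H$ in (I) and (II), and $G=H\times D$ in (III). The group $\Gamma$ acts properly and cocompactly on $\mathcal X$ from the left, while $G$ and $\mathbf A$ act from the right. All these actions preserve the product $\mu$ of Haar measure on $H$ with the measure on $\mathcal F$. We scale $\mu$ so that $\Gamma\backslash\mathcal X$ has mass $1$.

A frame $g=(h,\eta)$ determines a parametrised maximal flat
$$F_g\colon\mathbb R^r\to X,\qquad F_g(z,t)=(h\exp(z)o_H,\eta(t)),$$
which is isometric for a fixed Euclidean metric on $\mathbb R^r$. We also write $F_g$ for its image. Let $b_g\colon X\to\mathbb R^r$ be the nearest point projection to $F_g$, in these coordinates. It is $1$-Lipschitz, and $b_{ga}=b_g-a$ for $a\in\mathbf A$.

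We regard the roots of $G$ as linear forms on $\mathbb R^r$, so that $\mathrm{Ad}(a)$ scales the root space $\mathfrak g_\alpha$ in norm by $e^{\alpha(a)}$. Fix simple roots, and let $N^\pm<G$ be the corresponding opposite maximal unipotent subgroups. Put $\mathbf A_\alpha=\mathbf A\cap\ker\alpha$.

**Lemma 2.3.** *For every root $\alpha$ of $H$, the group $\mathbf A_\alpha$ is ergodic on $\Gamma\backslash\mathcal X$. In setting (II), its subgroup $\mathbb Z$ is already ergodic.*

*Proof.* The group $\mathbf A_\alpha$ is closed and non-compact. So (I) follows from Moore's theorem [Zim84, Theorem 2.2.6], and (III) from Theorem 2.2.

In (II) we use Hopf's argument. Let $f$ be continuous on $\Gamma\backslash\mathcal X$, and let $\bar f$ be the common limit of its forward and backward Birkhoff averages under $\mathbb Z$. By uniform continuity, the forward limit depends only on $h$ and $\eta|_{[0,\infty)}$, and the backward limit only on $h$ and $\eta|_{(-\infty,1]}$. Given the oriented edge $e=\eta|_{[0,1]}$, these two halves are independent. Hence $\bar f=\phi(h,e)$ almost everywhere, for some function $\phi$.

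Invariance gives $\phi(h,e)=\phi(h,e')$ whenever $ee'$ is a path without backtracking. This relation connects all oriented edges, since $\mathcal T$ is leafless and has a vertex of valence at least $3$. Thus $\bar f$ is a $\Gamma$-invariant function of $h$, and it is constant by density. ∎

**Lemma 2.4.**

1. *For fixed $\rho$, the volume of $b_g(B(x,\rho))$ tends to $0$ as $d(x,F_g)\to\infty$, uniformly in $g$.*
2. *Let $\alpha$ be a positive root and $1\ne u\in\exp\mathfrak g_{-\alpha}$. For each $R$, the function $\alpha\circ b_g$ is bounded above on the set of points within $R$ of both $F_g$ and $F_{gu}$.*
3. *Let $\alpha$ be a root of $H$ and $u\in\exp\mathfrak g_\alpha$. If $d(x_n,F_g)$ is bounded and $\alpha(b_g(x_n))\to+\infty$, then $d(x_n,F_{gu})$ is bounded and $b_{gu}(x_n)-b_g(x_n)\to0$.*

*Proof.* (1) It suffices to treat the two factors of $X$ separately. In $\Delta$, points outside an apartment project to its $(k-1)$-skeleton, which has volume zero.

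In $X_H$, use homogeneity to reduce to the flat $Ao_H$, with projection $b$, and to points $x_j=\exp(t_jY_j)o_H$. Here $t_j\to\infty$ and the $Y_j$ are unit tangent vectors orthogonal to $\mathfrak a$. We may assume that $Y_j\to Y$. Suppose that $d(x_j',x_j)\le\rho$ and $b(x'_j)\to Z$ along a subsequence. The segments from the flat to $x_j$ and $x'_j$ subconverge to asymptotic rays which project to $0$ and $Z$. The distance between these rays is convex, bounded, and at least its initial value, so it is constant. The rays therefore bound a flat half-strip, and $[Y,Z]=0$. Since $\mathfrak a$ is maximal abelian, this confines $Z$ to a proper subspace of $\mathfrak a$. So the bounded sets $b(B(x_j,\rho))$ lie in shrinking neighbourhoods of a hyperplane.

(2) Given such a point $x$, choose $a\in\mathbf A$ boundedly close to $b_g(x)$. Then $o$ is boundedly close to the translate of the standard flat by $a^{-1}ua$. (In setting (II), work in $X_H$.) The orbit map on $N^-\mathbf A$ is proper, so $a^{-1}ua$ lies in a fixed compact set. Its logarithm has norm $e^{\alpha(a)}\|\log u\|$, so $\alpha(a)$ is bounded above.

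(3) Choose $a_n\in\mathbf A$ boundedly close to $b_g(x_n)$. Then $gua_n=ga_nu_n$ with $u_n=a_n^{-1}ua_n\to1$, and $x_n$ is boundedly close to $F_{ga_n}(0)$. Both claims follow by continuity, since $b_{gu}-b_g=b_{ga_nu_n}-b_{ga_n}$. ∎

### 2.3. Automatic structures

Suppose that $\Gamma$ is automatic. By [ECH+92, Lemmas 2.3.2 and 2.3.9, Theorem 2.5.1], there is a regular language $L$ over a finite symmetric generating set which maps bijectively onto $\Gamma$ and has the following property. If two words of $L$ represent adjacent vertices of the Cayley graph, then their lengths differ by a bounded amount, and the paths they label from the identity are boundedly close at equal times.

Fix a deterministic automaton for $L$, with finite state set $Q$ and initial state $q_0$. Discard all states which lie on no accepting path. Let $\mathcal V$ be the directed graph with vertex set $\Gamma\times Q$ and an edge $(\gamma,q)\to(\gamma s,q')$ for each transition $q\xrightarrow{s}q'$. The group $\Gamma$ acts freely on its vertices. We place $(\gamma,q)$ at $\gamma o$ and measure all distances in $X$. Fix $R_0$ such that $\Gamma o$ is $R_0$-dense in $X$.

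Two directed paths in $\mathcal V$ with the same endpoints coincide. Otherwise, adding a common prefix and suffix would give two words of $L$ for one element. In particular, a directed path never repeats a vertex.

**Lemma 2.5.** *For some $\kappa$, the set $\Omega$ of all $\omega\subseteq\Gamma\times Q$ with the following properties is non-empty.*

- **(Ω1)** *$\omega$ meets $\{\gamma\}\times Q$ for every $\gamma\in\Gamma$.*
- **(Ω2)** *If $x\in\omega$, then all successors of $x$ lie in $\omega$, and exactly one predecessor $\Psi_\omega x$ does.*
- **(Ω3)** *$d(\Psi_\omega^nx,\Psi_\omega^ny)\le\kappa(d(x,y)+1)$ for all $x,y\in\omega$ and $n\ge0$.*

*The set $\Omega$ is compact and $\Gamma$-invariant.*

*Proof.* The vertices reachable from $(1,q_0)$ form a rooted tree $\mathcal R$. It satisfies (Ω1), and satisfies (Ω2) away from the root. The paths from the root to $x,y\in\mathcal R$ extend to words of $L$ by suffixes of bounded length. Hence their lengths, and their positions at equal times, differ by $O(d(x,y)+1)$. This gives (Ω3) for $\mathcal R$ whenever both iterates are defined. Any limit of sets $\gamma_j^{-1}\mathcal R$ with $\gamma_j\to\infty$ therefore lies in $\Omega$. The three conditions are closed and $\Gamma$-invariant. ∎

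### 2.4. Ergodic theory

We ignore null sets. An identity between families of transformations is meant to hold almost everywhere for each fixed value of the parameters.

A sequence in a metric space is *tight* if, for every $\varepsilon>0$, some bounded set contains its terms for a set of indices of lower density at least $1-\varepsilon$. For real sequences we define *tight from above* similarly.

Let $\sigma$ be an invertible measure preserving map of a $\sigma$-finite space. By Birkhoff's theorem, the forward and backward averages of a function in $L^1\cap L^2$ converge almost everywhere to the same integrable limit. If the measure is finite, it follows that $f(\sigma^{n}z)$ and $f(\sigma^{-n}z)$ are tight for every measurable real function $f$ and almost every $z$.

A *piecewise translation* of a $\sigma$-finite space $(W,m)$ is a map $\Phi\colon W\to W$ which is injective and measure preserving on each of countably many pieces. It satisfies $m(\Phi E)\le m(E)$, and it preserves $m$ if it is bijective. Its transfer operator $Pf(w)=\sum_{\Phi w'=w}f(w')$ preserves integrals.

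**Lemma 2.6.** *If $0\le f\le1$ is integrable and $Pf\ge f$, then $\Phi$ restricts to a bijection of $\{f>0\}$ which preserves $f$.*

*Proof.* Comparing integrals gives $Pf=f$. Hence $\int(Pf)^2=\int f^2=\int P(f^2)$. But $(Pf)^2\ge P(f^2)$, with strict inequality at any point which has two preimages in $\{f>0\}$. So almost every point has at most one such preimage, and the claim follows from $Pf=f$. ∎

## 3. Lines

In Sections 3–6 we work in one of the settings (I)–(III) and suppose that $\Gamma$ is automatic. Put $\mathcal Y=\mathcal X\times\Omega$. The group $\Gamma$ acts diagonally, and $G$ and $\mathbf A$ act on the first factor.

**Lemma 3.1.** *There is a Radon measure $\nu$ on $\mathcal Y$ which projects to $\mu$, is invariant under $\Gamma$ and $\mathbf AN^-$, and makes $\mathbf A$ ergodic on $\Gamma\backslash\mathcal Y$.*

*Proof.* The probability measures on the compact space $\Gamma\backslash\mathcal Y$ which project to $\mu$ form a non-empty compact convex set. The soluble group $\mathbf AN^-$ has a fixed point in it. Take an extreme fixed point. It is $\mathbf AN^-$-ergodic because $\mu$ is. Some element of $\mathbf A$ contracts $N^-$, so every $\mathbf A$-invariant $L^2$-function is $N^-$-invariant by Mautner's lemma. ∎

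We write $\mathbb E$ for integration over $\Gamma\backslash\mathcal Y$. The action of $\mathbf A$ on $\mathcal X$ is free and proper, so $\mu$ and $\nu$ descend to $\mathcal P=\mathcal X/\mathbf A$ and $\mathcal P\times\Omega$. We call the elements $F\in\mathcal P$ *flats*, and write $\nu_F$ for the conditional probability measure on $\Omega$.

We will often take the quotient by $\Gamma$ of a space of configurations with a marked vertex of $\mathcal V$. We identify such a quotient with the configurations whose marked vertex lies in $\{1\}\times Q$. It carries the restricted measure $m$, with counting measure on any discrete data. Moving the marked vertex is then a piecewise translation.

Let $W$ be the space of triples $(F,\omega,x)$ with $x\in\omega$, modulo $\Gamma$. Put $\Psi(F,\omega,x)=(F,\omega,\Psi_\omega x)$. The sets $E_R=\{d(x,F)\le R\}\subseteq W$ have finite measure. For a $\Gamma$-invariant function $f\ge0$, unfolding gives
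$$\mathbb E\sum_{x\in\omega}f(g,\omega,x)=\int_W\int_{\mathbf A}f(ga,\omega,x)\,da\,dm. \tag{3.1}$$

**Lemma 3.2.** *There are $R$ and $c>0$ such that $m(\Psi^nE_{R_0}\cap E_R)\ge c$ for all $n\ge0$.*

*Proof.* Fix $g$, $\omega$ and $n$. Triangulate $\mathbb R^r$ by simplices of diameter at most $1$. For each vertex $p$, choose $x_p\in\omega$ within $R_0$ of $F_g(p)$. Send $p$ to $\Psi_\omega^nx_p$, and extend to a continuous map $\phi\colon\mathbb R^r\to X$ by geodesic coning. By (Ω3) and convexity of balls, a simplex containing $p$ is sent into $B(\Psi_\omega^nx_p,\rho)$, where $\rho=\kappa(2R_0+2)$.

The map $b_g\circ\phi$ is at bounded distance from the identity, so it is surjective. Hence the sets $b_g(B(x,\rho))$ with $(F_g,\omega,x)\in\Psi^nE_{R_0}$ cover $\mathbb R^r$. Apply (3.1) to the volumes of their intersections with $[0,1)^r$. This gives
$$1\le\int_{\Psi^nE_{R_0}}\operatorname{vol}b_g(B(x,\rho))\,dm.$$
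The integrand is bounded, and the domain has measure at most $m(E_{R_0})$. By Lemma 2.4(1), for large $R$ the part of the domain outside $E_R$ contributes at most $1/2$, whatever $n$ is. ∎

A *line* is a directed path $\ell\colon\mathbb Z\to\mathcal V$. The shift is $(\sigma\ell)(n)=\ell(n+1)$. A path is *$F$-recurrent* if infinitely many of its vertices of positive index lie in some bounded neighbourhood of $F$.

**Proposition 3.3.** *There is a measurable $\Gamma$-equivariant assignment $F\mapsto\mathcal L(F)$ of shift-invariant sets of lines with the following properties, for almost every $F$.*

- **(L1)** *A line $\ell\in\mathcal L(F)$ is determined by $\ell(0)$. The space $\mathcal Z$ of pairs $(F,\ell)$ modulo $\Gamma$, marked at $\ell(0)$, has finite measure.*
- **(L2)** *If $\ell\in\mathcal L(F)$, then $\ell|_{[0,\infty)}$ is the only $F$-recurrent directed path in $\mathcal V$ starting at $\ell(0)$.*
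- **(L3)** *Each $\ell\in\mathcal L(F)$ is contained in $\omega$ with positive $\nu_F$-probability. Moreover, $\nu_F$-almost every $\omega$ contains some $\ell\in\mathcal L(F)$.*

*Proof.* *Step 1: an invariant set.* Let $f_N=\frac1N\sum_{n<N}\mathbf 1_{\Psi^nE_{R_0}}$, and let $f$ be a weak limit point of this sequence in $L^2(W)$. Then $0\le f\le1$ and $\int f\le m(E_{R_0})$. By Lemma 3.2, $f\neq0$.

The transfer operator $P$ of $\Psi$ is bounded on $L^2$, since $\Psi$ is boundedly finite-to-one. It satisfies $P\mathbf 1_{\Psi^nE_{R_0}}\ge\mathbf 1_{\Psi^{n+1}E_{R_0}}$, so $Pf\ge f$. By Lemma 2.6, for small $\varepsilon$ the set $Z=\{f>\varepsilon\}$ has finite positive measure and $\Psi$ restricts to a bijection of $Z$.

*Step 2: uniqueness of forward paths.* For $(F,\omega,x)\in Z$, iterating $(\Psi|_Z)^{-1}$ gives a directed path from $x$. It is $F$-recurrent by Poincaré recurrence. We claim that almost surely there is no other such path in $\mathcal V$.

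By (Ω2), any other path from $x$ lies in $\omega$. So it passes through $B=\Psi^{-1}Z\setminus Z$. If it is $F$-recurrent, then the corresponding point of $B$ lies in $\Psi^nE_R$ for some $R$ and infinitely many $n$. The sets $\Psi^{-n}B$ are pairwise disjoint, because $\Psi Z\subseteq Z$. Therefore
$$\sum_n m(B\cap\Psi^nE_R)\le\sum_n m(\Psi^{-n}B\cap E_R)\le m(E_R)<\infty.$$
The Borel–Cantelli lemma proves the claim.

*Step 3: removing the dependence on $\omega$.* Put $p(F,x)=\nu_F\{\omega:(F,\omega,x)\in Z\}$. This function is bounded by $1$ and has integral $m(Z)$. By Step 2, the successor of $x$ in $Z$ depends only on $(F,x)$. It thus defines a piecewise translation $\Phi$ of $\{p>0\}$. As $\Psi|_Z$ is bijective,
$$p(F,x')=\sum_{\Phi(F,x)=(F,x')}p(F,x).$$
By Lemma 2.6, $\Phi$ is a bijection preserving $p$.

Choose $\varepsilon'>0$ such that $\{p>\varepsilon'\}$ has positive measure, and let $\mathcal L(F)$ consist of the parametrised $\Phi$-orbits in this set. Then (L1) and (L2) hold. If $(F,\omega,x)\in Z$, then the $\Phi$-orbit of $(F,x)$ is its orbit in $Z$, and so lies in $\omega$. This gives the first part of (L3). The event in the second part is $\mathbf A$-invariant and has positive probability, so it holds almost surely by Lemma 3.1. ∎

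We write $\mathcal L(g)$ for $\mathcal L(g\mathbf A)$. The shift preserves the finite measure on $\mathcal Z$. In particular, the sequences $d(\ell(\pm n),F)$ are almost surely tight.

## 4. Synchronous classes

Write $\ell\sim\ell'$ if $\sup_{n\in\mathbb Z}d(\ell(n),\ell'(n))<\infty$. We call the equivalence classes in $\mathcal L(F)$ simply *classes*.

**Lemma 4.1.** *The following hold for almost every flat $F$, with frame $g$.*

1. *If $\ell,\ell'\in\mathcal L(F)$ and $d(\ell(n),\ell'(n))$ is bounded for $n\ge0$, or for $n\le0$, then $\ell\sim\ell'$.*
2. *If $\ell\sim\ell'$ and $\alpha$ is a root, then the limit*
$$\delta_\alpha(\ell',\ell)=\lim_{N\to\infty}\frac1N\sum_{n<N}\alpha\big(b_g(\ell'(\pm n))-b_g(\ell(\pm n))\big)$$
*exists and is the same for both signs.*
3. *There are exactly $J$ classes, where $J<\infty$ is independent of $F$. The lines of $\mathcal L(F)$ contained in $\omega$ all lie in one class, and each class occurs in this way with $\nu_F$-probability $1/J$.*

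*Proof.* Consider triples $(F,\ell,\ell')$ modulo $\Gamma$, marked at $\ell(0)$. Those with $\sup_{n\ge0}d(\ell(n),\ell'(n))\le R$ form a set of finite measure, by (L1). The simultaneous shift preserves measure and maps this set into itself, so the set is invariant. The same holds for $n\le0$. This proves (1), and Birkhoff's theorem on these sets gives (2).

By (Ω3) and (1), lines contained in one $\omega$ are equivalent. By (L3), almost every $\omega$ thus determines a class, and each of the countably many classes occurs with positive probability. The probability of the class determined by $\omega$ is an $\mathbf A$-invariant function on $\Gamma\backslash\mathcal Y$. It is therefore constant, which gives (3). ∎

For a root $\alpha$, define functions on $\mathcal Z$ by $\alpha_n(F,\ell)=\alpha\big(b_g(\ell(n))-b_g(\ell(0))\big)$, where $g$ is any frame of $F$.

**Lemma 4.2.** *For every simple root $\alpha$ of $G$ we have $m\{\alpha_n<-R\}=m\{\alpha_{-n}>R\}$ and*
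$$\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n<N}m\{\alpha_{-n}>R\}=0.$$

*Proof.* The first claim holds because $\alpha_{-n}\circ\sigma^n=-\alpha_n$.

Fix $1\ne u\in\exp\mathfrak g_{-\alpha}$. Since $\nu$ is $u$-invariant, for almost every $(g,\omega)$ the set $\omega$ contains a line $\ell'\in\mathcal L(gu)$. If $\ell\in\mathcal L(g)$ also lies in $\omega$, then $d(\ell(-n),\ell'(-n))$ is bounded for $n\geq 0$ by (Ω3). So the distances from $\ell(-n)$ to $F_g$ and to $F_{gu}$ are both tight. By Lemma 2.4(2), $\alpha_{-n}(F_g,\ell)$ is tight from above. By (L3) this holds almost everywhere on $\mathcal Z$. The second claim follows from Fatou's lemma and dominated convergence. ∎

**Lemma 4.3.** *Every simple root $\alpha$ of $H$ is of one of the following two types.*

- ***Tight:*** *the sequences $(\alpha_n)_{n\ge0}$ and $(\alpha_{-n})_{n\ge0}$ are tight almost everywhere.*
- ***Escaping:*** *there is a sequence $N_j\to\infty$ such that, almost everywhere, for every $R$ and both signs, the proportion of $n\in[0,N_j)$ with $\pm\alpha_{\pm n}\le R$ tends to $0$.*

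*Proof.* Consider the measure preserving map $(z,t)\mapsto(\sigma z,t+\alpha_1(z))$ of $\mathcal Z\times\mathbb R$. Let $\varphi_R$ be the Birkhoff limit of the indicator function of $\mathcal Z\times[-R,R]$. A point where some $\varphi_R$ is positive lies in an invariant set $\{\varphi_R>\varepsilon\}$ of finite measure, so both sequences are tight there. Where all $\varphi_R$ vanish, both sequences visit every bounded set with density zero.

Which alternative holds depends only on the class of the line. By Lemmas 3.1 and 4.1(3), the same alternative holds almost everywhere. If it is the second, then Lemma 4.2 gives
$$\frac1N\sum_{n<N}m\{\pm\alpha_{\pm n}\le R\}\to0$$
for every $R$. Pass to a subsequence to obtain convergence almost everywhere. ∎

Let $\mathcal M$ be the space of pairs $(g,\ell)$ with $\ell\in\mathcal L(g)$, modulo $\Gamma$ and marked at $\ell(0)$. By (L1) it is a subset of $\mathcal X\times Q$. For compact $\mathcal K\subseteq\mathcal X$, put $\mathcal M_{\mathcal K}=\mathcal M\cap(\mathcal K\times Q)$.

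**Lemma 4.4.** *Let $\xi\in G$. For all $(g,\ell)\in\mathcal M_{\mathcal K}$ outside a set whose measure tends to $0$ as $\xi\to1$, there is $\ell'\in\mathcal L(g\xi)$ with $\ell'(0)=\ell(0)$ such that:*

1. *if $\ell$ is $F_{g\xi}$-recurrent, then $\ell'(n)=\ell(n)$ for all $n\ge0$;*
2. *if $\xi\in N^-$, then $\ell'(n)=\ell(n)$ for all $n\le0$.*

*Proof.* The existence of $\ell'$ follows from continuity of translations in $L^1(\mathcal X\times Q)$. Part (1) then follows from (L2).

For (2), let $\mathcal M'\subseteq\mathcal Y\times Q$ consist of those $(g,\omega,q)$ for which $\omega$ contains a line of $\mathcal L(g)$ through $(1,q)$. As $\nu$ is $N^-$-invariant, the points of $\mathcal M'$ over $\mathcal K$ which $\xi$ moves out of $\mathcal M'$ have measure tending to $0$. Backward paths in $\omega$ are unique. So if (2) fails for $(g,\ell)$, then every $\omega\supseteq\ell$ gives such a point. Hence the integral of $\nu_{F_g}\{\omega:\omega\supseteq\ell\}$ over the set where (2) fails tends to $0$. This function is positive by (L3), so the measure of that set tends to $0$ as well. ∎

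## 5. Holonomy

The aim of this section is the following result.

**Proposition 5.1.** *No simple root of $H$ is escaping.*

Suppose that $\alpha$ is escaping. Write $\beta_g=\alpha\circ b_g$ and $\delta=\delta_\alpha$. Choose an $\mathfrak{sl}_2$-triple in $\mathfrak g_\alpha\oplus\mathfrak a\oplus\mathfrak g_{-\alpha}$, and let $u_s^+$, $a_\tau$, $u_s^-$ be the corresponding one-parameter subgroups. They commute with $\mathbf A_\alpha$, and $\alpha(a_\tau)=2\tau$. For $s,t$ near $0$,
$$u_s^+u_t^-=u^-_{t'}\,a_\tau\,u^+_{s'},\qquad s'=\frac s{1+st},\quad t'=\frac t{1+st},\quad\tau=\log(1+st).\tag{5.1}$$

**Lemma 5.2.** *Fix $s\in\mathbb R$ and a sign. For almost every $g$ and every $\ell\in\mathcal L(g)$, there is a unique $\ell'\in\mathcal L(gu_s^\pm)$ with $\ell'(\pm n)=\ell(\pm n)$ for all large $n$.*

*Proof.* Uniqueness follows from (L1). For the sign $+$, put $y=g$ and $\mathcal L(y)=\mathcal L(g)$. For the sign $-$, put $y=(g,\omega)$ and let $\mathcal L(y)$ be the set of lines of $\mathcal L(g)$ contained in $\omega$. In both cases the measure on the space of $y$'s is invariant under $\mathbf A$ and $u^\pm_s$. Let $V(y)$ be the set of vertices on the lines of $\mathcal L(y)$.

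It suffices to show that each $\ell\in\mathcal L(y)$ has a vertex in $V(yu_s^\pm)$. Indeed, for the sign $+$, the line $\ell$ is $F_{gu_s^+}$-recurrent by Lemma 2.4(3) and the escaping property, so (L2) applies. For the sign $-$, backward paths in $\omega$ are unique, and (L3) lets us pass from $\mathcal L(y)$ to $\mathcal L(g)$.

For $x\in V(y)$, put $I(y,x)=\{s\in\mathbb R:x\notin V(yu_s^\pm)\}$. By Fubini's theorem and the Lebesgue density theorem, this set almost surely has density zero at $0$. For $a\in\mathbf A$ we have $I(ya,x)=e^{\mp\alpha(a)}I(y,x)$. So the rescaled set $I'(y,x)=e^{\mp\beta_g(x)}I(y,x)$ is unchanged when $y$ is replaced by $ya$.

Fix $\varepsilon>0$. Let $\rho(y,x)>0$ be the largest $\rho\le1$ such that $|I'(y,x)\cap[-t,t]|\le\varepsilon t$ for all $t\le\rho$. This defines a function on a finite measure space preserved by the shift, namely $\mathcal Z$ or its extension by $\omega$. Hence $1/\rho(y,\ell(\pm n))$ is a tight sequence. Since $\alpha$ is escaping, for any $M$ there is $n$ with
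$$Me^{\mp\beta_g(\ell(\pm n))}\le\rho(y,\ell(\pm n)).$$
For this $n$ we have $|I(y,\ell(\pm n))\cap[-M,M]|\le\varepsilon M$. As $\varepsilon$ and $M$ are arbitrary, $\ell$ meets $V(yu_s^\pm)$ for almost every $s$.

So the lemma holds for almost every $s$. The set of $s$ for which it holds is invariant under positive scaling, by conjugation with $a_\tau$. It is therefore all of $\mathbb R$. ∎

Define transformations of $\mathcal M$, written on the right, by
$$(g,\ell)U_s^\pm=(gu_s^\pm,\ell'),\qquad(g,\ell)A_\tau=(ga_\tau,\ell).$$
By uniqueness, each of these three families is a one-parameter group which commutes with $\mathbf A_\alpha$, and $A_\tau U_s^\pm A_{-\tau}=U^\pm_{e^{\pm2\tau}s}$. They preserve measure, since they are bijections of countable fibres over measure preserving maps. Let $\mathcal G$ be the group they generate.

**Lemma 5.3.** *The group $\mathcal G$ preserves $\sim$ and $\delta$.*

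*Proof.* This is clear for $A_\tau$. The map $U_s^\pm$ leaves one tail of each line unchanged, so it preserves $\sim$ by Lemma 4.1(1).

Compute $\delta$ along that tail and along the subsequence $N_j$. Replacing $\beta_g$ by $\beta_{gu_s^\pm}$ changes each summand by a bounded amount, since both functions are Lipschitz. By Lemma 2.4(3), tightness of the distance to the flat and the escaping property, the change is arbitrarily small for all but an arbitrarily small proportion of the summands. So the limit is unchanged. ∎

Let $\widehat{\mathcal X}$ be the space of pairs $(g,\mathcal C)$ modulo $\Gamma$, where $\mathcal C$ is a class in $\mathcal L(g)$. Give each class weight $1/J$. By Lemma 4.1(3), this probability space is a factor of $\Gamma\backslash\mathcal Y$. The group $\mathcal G$ acts on it and preserves the measure.

Let $\varsigma(g,\ell)$ be the mean of $\delta(\ell,\ell')$ over the finitely many $\ell'\sim\ell$ in $\mathcal L(g)$ for which $\ell'(0)$ is closest to $F_g(0)$. For equivalent lines,
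$$\varsigma(g,\ell_1)-\varsigma(g,\ell_2)=\delta(\ell_1,\ell_2).$$
By Lemma 5.3, for $U\in\mathcal G$ and $z\in\mathcal M$ the number
$$\theta(U,y)=\varsigma(z)-\varsigma(zU)$$
depends only on the image $y\in\widehat{\mathcal X}$ of $z$. Thus $\theta$ is a cocycle, and $\mathcal G$ acts on $\widehat{\mathcal X}\times\mathbb R$ by $(y,t)U=(yU,t+\theta(U,y))$. Let $\overline{\mathcal G}$ be the resulting group of transformations.

**Lemma 5.4.** *For all sufficiently small $s$ and $t$, the relation $U_s^+U_t^-=U^-_{t'}A_\tau U^+_{s'}$ holds in $\overline{\mathcal G}$, with $s',t',\tau$ as in (5.1).*

*Proof.* Put $C=U_s^+U_t^-U^+_{-s'}A_{-\tau}U^-_{-t'}$. By (5.1), $C$ fixes the frame $g$ and permutes $\mathcal L(g)$.

Choose a compact set $\mathcal K$ such that the image of $\mathcal M_{\mathcal K}$ in $\widehat{\mathcal X}$ has measure greater than $1-\frac1{2J}$. Apply Lemma 4.4 with a compact neighbourhood of $\mathcal K$. It shows that each factor of $C$ leaves $\ell(0)$ unchanged outside a set whose measure tends to $0$ with $s$ and $t$. All factors preserve measure. So by (L1), for small $s$ and $t$ the map $C$ fixes all of $\mathcal M_{\mathcal K}$ except a set of measure less than $\frac1{2J}$. Hence the classes which contain a $C$-fixed line have measure greater than $1-\frac1J$.

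The number of such classes in $\mathcal L(g)$ is an $\mathbf A_\alpha$-invariant function of $g$, because $C$ commutes with $\mathbf A_\alpha$. By Lemma 2.3 it is constant, and so it equals $J$. Thus every class contains a fixed line $\ell_0$.

If $\ell\sim\ell_0$, then Lemma 5.3 gives $\ell C\sim\ell_0$ and $\delta(\ell C,\ell_0)=\delta(\ell,\ell_0)$. So $C$ fixes every class and $\theta(C,\cdot)=0$. ∎

**Lemma 5.5.** *We have $\theta(A_n,\cdot)/n\to2$ in measure as $n\to\infty$.*

*Proof.* Work on $\Gamma\backslash\mathcal Y$ and put $a=a_1$, so that $\beta_{ga}=\beta_g-2$. For $y=(g,\omega)$ define two averages.

- Let $\varphi_N(y)$ be the mean of $\beta_g(\Psi_\omega^nx)$ over $0\le n<N$ and over the vertices $x\in\omega$ within $R_0$ of $F_g(0)$.
- Let $\chi_N(y)$ be the mean of $\beta_g(\ell(-n))-\varsigma(g,\ell)$ over $0\le n<N$ and over those lines $\ell\in\mathcal L(g)$ in $\omega$ for which $\ell(0)$ is closest to $F_g(0)$.

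Each $\varphi_N$ is a bounded function. By (Ω3), the functions $e_N(y)=\varphi_N(ya)-\varphi_N(y)$ are bounded uniformly in $N$, and $\rho=\sup_N|\chi_N-\varphi_N|$ is finite almost everywhere. If $\ell$ and $\ell'$ are lines used for $y$ and $ya$ respectively, then
$$\delta(\ell',\ell)-2-\varsigma(ga,\ell')+\varsigma(g,\ell)=\theta(A_1,y)-2.$$
Hence $\chi_N(ya)-\chi_N(y)\to\theta(A_1,y)-2$ almost everywhere.

Let $e$ be a weak limit point of $(e_N)$ in $L^2$. Each $e_N$ is orthogonal to the $a$-invariant functions, so $e$ is too. By Mazur's lemma, suitable convex combinations of tails of $(e_N)$ converge to $e$ almost everywhere. Take the same combinations of the functions $\chi_N-\varphi_N$ and sum along an orbit of $a$. In the limit we obtain
$$\Big|\theta(A_n,y)-2n-\sum_{i<n}e(ya^i)\Big|\le\rho(y)+\rho(ya^n).$$
Divide by $n$. The right side tends to $0$ in measure, and the average of $e$ tends to $0$ by the mean ergodic theorem. ∎

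*Proof of Proposition 5.1.* Consider the map $u_t^-a_\tau u_s^+\mapsto U_t^-A_\tau U_s^+$ from a neighbourhood of the identity in $\mathrm{SL}_2(\mathbb R)$ to $\overline{\mathcal G}$. By Lemma 5.4 and the relations listed before Lemma 5.3, it is a local homomorphism. A local homomorphism from a simply connected Lie group to an abstract group extends to a homomorphism [Che46, Chapter II, §VII, Theorem 3]. We therefore obtain a homomorphism $\widetilde{\mathrm{SL}}_2(\mathbb R)\to\overline{\mathcal G}$ sending $a_\tau$ to $A_\tau$ for all $\tau$.

A lift $w$ of the Weyl element satisfies $a_\tau wa_\tau=w$. Let $U\in\mathcal G$ represent its image. Then for every $n$ and almost every $y$,
$$\theta(A_n,y)+\theta(U,yA_n)+\theta(A_n,yA_nU)=\theta(U,y).$$
Divide by $n$ and take limits in measure. Since $A_n$ and $U$ preserve the measure on $\widehat{\mathcal X}$, Lemma 5.5 gives $2+0+2=0$. This is a contradiction. ∎

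## 6. Tight roots

**Proposition 6.1.** *The simple roots of $H$ are not all tight.*

*Proof.* Suppose that they are. Let $p_n\in X_H$ be the first coordinate of $\ell(n)$. The simple roots span $\mathfrak a^*$ and the distances $d(\ell(\pm n),F)$ are tight. So $(p_n)_{n\ge0}$ and $(p_{-n})_{n\ge0}$ are tight for almost every line.

**Setting (I).** Here $X=X_H$, so a line returns infinitely often to a finite set of vertices. This is impossible, since lines do not repeat vertices.

**Setting (II).** Fix a simple root $\alpha$. For $g=(h,\eta)$, let $\mathcal L_R(g)$ be the set of $\ell\in\mathcal L(g)$ which lie within $R$ of $\{ho_H\}\times\eta(\mathbb R)$ for a set of times $n\ge0$ of lower density greater than $1/2$. By tightness, $\mathcal L(g)=\bigcup_{R\in\mathbb N}\mathcal L_R(g)$.

Each $\mathcal L_R(g)$ is finite up to shifting. Indeed, for large $N$ each of its lines visits at least $N/2$ vertices of this tube within distance $O(N)$ of $F_g(0)$. There are only $O(N)$ such vertices, and lines which do not differ by a shift are disjoint.

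Let $c_g(\ell)$ be the infimum of those $c$ for which $\{n\ge0:\alpha(b_g(\ell(n)))\le c\}$ has lower density at least $1/2$. It is finite by tightness, and is unchanged by shifting $\ell$. The finite set
$$C_R(g)=\{c_g(\ell):\ell\in\mathcal L_R(g)\}\subseteq\mathbb R$$
is invariant under the actions of $\Gamma$ and $\mathbb Z$ on $g$. By Lemma 2.3 it is almost everywhere constant. So $\{c_g(\ell):\ell\in\mathcal L(g)\}$ is almost everywhere equal to one non-empty countable set $C$.

However, $c_{ga}=c_g-\alpha(a)$ for $a\in A$. Hence $C$ is invariant under every translation of $\mathbb R$, which is absurd.

**Setting (III).** Apply Birkhoff's theorem to the shift on $\mathcal M/\mathbb Z^k$ and the functions $\phi(h^{-1}p_0)$, where $\phi\in C_c(X_H)$. These functions are bounded, and have supports of finite measure by (L1). Together with tightness, this shows that the empirical distributions of $(p_n)_{n\ge0}$ and $(p_{-n})_{n\ge0}$ converge to the same probability measure $\lambda(\ell)$ on $X_H$. In particular, $\lambda(\ell)$ is determined by either tail of $\ell$. We regard $\lambda$ as a function on $\mathcal M\subseteq G\times Q$.

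*Step 1: $\lambda$ is constant on a set of positive measure.* By Lemma 4.2 and tightness, for almost every line there are $R$ and infinitely many $n\ge0$ such that
$$d(\ell(n),F)\le R,\qquad d(p_n,p_0)\le R,\qquad\alpha_n\ge-R\ \text{ for all simple roots $\alpha$ of $D$}.$$
Let $B^+$ and $N_D^-$ be the positive minimal parabolic subgroup and the negative maximal unipotent subgroup of $D$. For fixed $\xi\in B^+$, the conjugates $a^{-1}\xi a$ stay bounded while the simple roots are bounded below on $a\in\mathbb Z^k$. It follows that $\ell$ is $F_{g\xi}$-recurrent for every $\xi\in H\times B^+$.

By Lemma 4.4, we therefore have $(g\xi,q)\in\mathcal M$ and $\lambda(g\xi,q)=\lambda(g,q)$ for all $(g,q)\in\mathcal M_{\mathcal K}$ outside a set whose measure tends to $0$ as $\xi\to1$ in $H\times B^+$ or in $N_D^-$. The product map from these two groups is a homeomorphism onto a neighbourhood of the identity in $G$. So the same statement holds as $\xi\to1$ in $G$. By Fubini's theorem, $\lambda(\cdot,q)$ takes a single value $\lambda_0$ on a set of positive measure, for some $q$.

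*Step 2: recurrence.* The stabiliser of $\lambda_0$ in $H$ is compact, so it fixes a point $p\in X_H$. Let $\Lambda<\Gamma$ be the stabiliser of $p$. It acts properly on $\Delta$.

Apply Poincaré recurrence in $\mathcal Z$ to the set where $\ell(0)=(1,q)$, $\lambda(\ell)=\lambda_0$ and $d(\ell(0),F)\le R$, for large $R$. Almost every line in this set has infinitely many vertices $(\gamma,q)$ within $R$ of $F$ such that $\gamma^{-1}\lambda_0=\lambda_0$. These elements $\gamma$ lie in $\Lambda$. So, for a sufficiently large compact open set $\mathcal O\subseteq D$, a set of $\eta\in\mathcal O$ of positive measure satisfies $\eta a\in\Lambda\mathcal O$ for infinitely many $a\in\mathbb Z^k$.

*Step 3: decay.* Let $e(a)$ be the measure of $\{\eta\in\mathcal O:\eta a\in\Lambda\mathcal O\}$. Put $B_\varepsilon=\{h\in H:d(ho_H,p)\le\varepsilon\}$, and let $v_\varepsilon$ be its Haar measure. Define
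$$f_\varepsilon(g)=\sum_{\gamma\in\Gamma}\mathbf 1_{B_\varepsilon\times\mathcal O}(\gamma g).$$
For $\varepsilon\le1$ these functions are uniformly bounded, and are invariant under $K\times K_D$ for a fixed compact open subgroup $K_D$. Both $\mathbb Ef_\varepsilon$ and $\mathbb Ef_\varepsilon^2$ are $O(v_\varepsilon)$. Since $\Lambda B_\varepsilon=B_\varepsilon$, Theorem 2.2 gives constants $C',c'>0$ with
$$v_\varepsilon e(a)\le\int_{B_\varepsilon\times\mathcal O}f_\varepsilon(ga)\,d\mu(g)=\mathbb E\big[f_\varepsilon(g)f_\varepsilon(ga)\big]\le C'\big(v_\varepsilon^2+e^{-c'|a|}v_\varepsilon\big).$$
Divide by $v_\varepsilon$ and let $\varepsilon\to0$. We obtain $e(a)\le C'e^{-c'|a|}$, which is summable over $\mathbb Z^k$. By the Borel–Cantelli lemma, this contradicts Step 2. ∎

## 7. Proofs of the main results

**Theorem 7.1.** *In each of the settings (I), (II) and (III), the group $\Gamma$ is not automatic.*

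*Proof.* Suppose that $\Gamma$ is automatic. By Lemma 4.3 and Proposition 5.1, every simple root of $H$ is tight. This contradicts Proposition 6.1. ∎

*Proof of Theorems A, B and C.* By Lemma 2.1, a lattice as in Theorem A falls under setting (II). Theorem B is setting (I).

For Theorem C, recall that a group is automatic if and only if a finite index subgroup is [ECH+92, Theorem 4.1.4]. The groups in question are virtually torsion-free, and central isogenies take $S$-arithmetic subgroups to $S$-arithmetic subgroups [Mar91, §I.3.2]. So we may assume that $\mathbf G$ is simply connected and that the group is $\mathbf G(\mathcal O_S)$. If $\mathbf G(\mathbb K_v)$ is non-compact for some finite $v\in S$, then we are in setting (III). Otherwise a finite index subgroup falls under setting (I). ∎

*Proof of Corollary F.* Hyperbolic groups are biautomatic, and biautomaticity passes to direct products [ECH+92]. It also passes to finite index subgroups and to centralisers of finite sets [GS91, Theorem 3.1 and Proposition 4.3]. This proves one implication.

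Conversely, let $\Gamma$ be a biautomatic uniform lattice. By Lemma 2.1 and [Rag72, Theorem 5.22], the ambient group splits as $\prod_iG_i$ in such a way that $\Gamma$ contains a product $\prod_i\Gamma_i$ of uniform lattices $\Gamma_i<G_i$ with finite index. Each $\Gamma_i$ is either an irreducible lattice in a real Lie group, a lattice in $T$, or a lattice as in setting (II).

These lattices are finitely generated and have trivial centre. So each $\Gamma_i$ is the centraliser of a finite subset of $\prod_i\Gamma_i$, and is biautomatic. By Theorem 7.1, each $G_i$ is either $T$ or a simple Lie group of real rank one. The projection of $\Gamma$ to $G_i$ contains $\Gamma_i$ with finite index, so it is a uniform lattice and hence hyperbolic. Finally, $\Gamma$ has finite index in the product of these projections. ∎
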